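\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[theorem]{Remark}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GK}{GKdim}
\def\St{{\rm St}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\m{{\mathfrak m}}
\def\n{{\mathfrak n}}
\def\fa{{\mathfrak a}}
\def\fl{{\mathfrak l}}
\def\fo{{\mathfrak o}}
\def\fp{{\mathfrak p}}
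\def\fr{{\mathfrak r}}
\def\so{{\mathfrak{so}}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\K{{\mathbb K}}
\def\cA{{\cal A}}
\def\cC{{\cal C}}
\def\cK{{\cal K}}
\def\cM{{\cal M}}
\def\cP{{\cal P}}

\title{Isomorphism and Morita Equivalence Problems for Primitive Quotients of Enveloping Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\g$ be a complex simple Lie algebra.
We determine when the quotients of $U(\g)$ by two arbitrary primitive ideals of infinite codimension are Morita equivalent, and when they have isomorphic matrix rings of the same size, leaving aside two nilpotent orbits in type $B_3$.
Morita equivalent quotients are always related by a diagram automorphism and one indecomposable projective functor, and both questions are decided by the characters of simple highest weight modules.
We deduce that the rigidity found by Dixmier for $\mathfrak{sl}_2$ fails in higher rank: for every $m\geq 3$ there are distinct maximal ideals of $U(\mathfrak{sp}_{2m})$ with isomorphic infinite-dimensional quotients.
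\end{abstract}

\section{Introduction}

Let $\g$ be a complex simple Lie algebra and let $U$ be its enveloping algebra.
If $\g=\mathfrak{sl}_2$, the infinite-dimensional primitive quotients of $U$ are the noncommutative deformations of the Kleinian singularity of type $A_1$.
Dixmier \cite{dixmier} proved that no two of them are isomorphic, and Hodges \cite{hodges} found their Morita equivalence classes.
Dixmier's theorem was extended to the deformations of Kleinian singularities of type $A$ by Bavula and Jordan \cite{bavjord}, and to those of type $D$ by Levy \cite{levy} (see \cite{castellan} for the Poisson counterpart).
In each of these cases two algebras are isomorphic only when a symmetry of the singularity carries one parameter to the other.

One can also keep Dixmier's question and let $\g$ grow.
A primitive quotient $U/I$ is then attached to a nilpotent orbit, but it need not be a deformation of the functions on that orbit.
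It may have any Goldie rank and infinite global dimension, and many ideals $I$ share a central character.
The translation principle \cite{borhojantzen,jantzen} supplies some Morita equivalences between these algebras.
In the opposite direction, Tikaradze \cite{tik1,tik2} has used reduction modulo $p$ to recover $\g$ from the derived category of $U$ or of its fixed rings.
Here we treat the Morita equivalence and isomorphism problems for all primitive ideals at once.

The answer is given in terms of characters.
Multiply the character of each simple highest weight module killed by $I$ by the Weyl denominator.
The resulting numerators form a basis of a lattice $\cK(I)$, which is stable under the Weyl group $W$.
By a {\it matching} from $I$ to $J$ we mean an isomorphism of $W$-modules $\cK(I)\to\cK(J)$ which respects these bases and changes highest weights by integral weights (Def.~\ref{matching}).
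In Sect.~2 we show that every matching is induced by an indecomposable projective functor, and that this functor is a Morita equivalence.
Sects.~3--5 contain the converse.
Thus two infinite-dimensional primitive quotients $U/I$, $U/J$ are Morita equivalent if and only if there is a matching from $\sigma(I)$ to $J$ for some diagram automorphism $\sigma$ (Thm.~\ref{morita}).
Moreover $\Mat_r(U/I)\cong\Mat_r(U/J)$ for some $r$ if and only if there is such a matching which preserves the classes of the numerators in the coinvariant algebra of $W$ (Thm.~\ref{stable}).
Both conditions can be checked from Kazhdan--Lusztig polynomials.

For the ideals defined by regular twisted differential operators on partial flag varieties, the second condition forces $J=\sigma(I)$, in line with the Kleinian case (Cor.~\ref{flags}).
In general it does not.
In Sect.~6 we solve the isomorphism problem for the family of simple quotients of $U(\mathfrak{sp}_{2m})$ which contains the even part of the Weyl algebra (Thm.~\ref{typeC}).
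For example, the simple quotients of $U(\mathfrak{sp}_6)$ with infinitesimal characters
$$\tfrac12(75,9,5)\quad\mbox{and}\quad\tfrac12(45,25,3)$$
are isomorphic algebras of Gelfand--Kirillov dimension $6$.

As in \cite{bkk,tik1}, we start from the Poisson bracket on the centre of a reduction modulo $p$.
That centre does not see a rational central character, so we retain the algebra over the Witt vectors and complete it at the vertex of the centre.
A Morita equivalence then gives two actions of the same simple group by outer automorphisms of one complete algebra.
The main step is to prove that they are conjugate on the normalizer of a maximal torus (Lemma~\ref{conjugate}).
The idea of transporting gradings by conjugating tori of outer automorphisms is familiar for finite-dimensional algebras \cite{rouquier}.
We also rely on work of Losev and Panin \cite{losev,lospan}, and on the classification of shared orbits by Brylinski and Kostant \cite{bk}.

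Two points are left open.
Because of triality, our proof does not cover the quotients of $U(\so_7)$ of Gelfand--Kirillov dimension $10$ or $12$.
Also, passing from $\Mat_r$ to $r=1$ is a cancellation problem for projective modules, which we settle only for the families in Cor.~\ref{flags} and Thm.~\ref{typeC}.

{\it Notation.}
Isomorphisms and equivalences are linear over the base ring.
Let $G$ be the simply connected Chevalley group of $\g$, with maximal torus $T$, Cartan subalgebra $\h$, root lattice $Q$ and weight lattice $\Lambda$.
Let $Q_+$ be the monoid generated by the positive roots.
The identity counts as a diagram automorphism.
We write $\Delta(\nu)$ and $L(\nu)$ for the Verma module and the simple module of highest weight $\nu-\rho$, $\chi_\nu$ for their central character, and $P(\nu)$ for the projective cover of $L(\nu)$ in category ${\cal O}$.
A weight $\lambda$ is {\it dominant} if $\langle\lambda,\alpha^\vee\rangle\notin\Z_{<0}$ for all $\alpha>0$.
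If $D$ is the Weyl denominator, the {\it numerator} of $N\in{\cal O}$ is $n(N)=D\ch N\in\Z[\h^*]$, so that $n(\Delta(\nu))=e^\nu$.
We write $x\equiv y$ if $x-y$, expanded as a power series on $\h$, lies in the ideal generated by the $W$-invariants without constant term.

\section{Projective Functors and Characters}

A {\it projective functor} is a direct summand of $V\otimes-$, where $V$ is a finite-dimensional $\g$-module.
Such a functor $\theta$ has a two-sided adjoint $\theta^*$ of the same kind, which is indecomposable if $\theta$ is.
Let $\lambda$ be dominant and let $U_\lambda=U/\Ann\Delta(\lambda)$.
We use the following results of Bernstein and Gelfand \cite[\S\S3, 5]{bg}.

(P1) The functor $X\mapsto X\otimes_U\Delta(\lambda)$ is fully faithful on Harish-Chandra $(U,U_\lambda)$-bimodules.

(P2) The rule $\theta\mapsto\theta\Delta(\lambda)$ is a bijection from the indecomposable projective functors starting at $\chi_\lambda$ to the modules $P(\nu)$ such that $\nu\in\lambda+\Lambda$ and $\langle\nu,\alpha^\vee\rangle\leq0$ for every positive root $\alpha$ orthogonal to $\lambda$.

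(P3) The operator induced by a projective functor on numerators commutes with $W$.

The Kazhdan--Lusztig character formula (see \cite{soergel} for non-integral weights) and the identity $P_{sx,w}=P_{x,w}$ for $sw<w$ give a sign rule.
If $\alpha$ is simple in the integral root system of $\nu$, then
\begin{equation}\label{sign}
\langle\nu,\alpha^\vee\rangle>0\quad\Longrightarrow\quad s_\alpha n(L(\nu))=-n(L(\nu)).
\end{equation}

Fix primitive ideals $I,J$ with central characters $\chi_\lambda,\chi_\mu$, where $\lambda,\mu$ are dominant, and put $A=U/I$, $A'=U/J$.
Let $\Irr(I)$ be the set of all $L(\nu)$ killed by $I$, and let $\cK(I)\subset\Z[W\lambda]$ be the span of their numerators.
Some member of $\Irr(I)$ is a faithful $A$-module by Duflo's theorem, and $\Ann L(\lambda)$ is the only maximal ideal containing $I$ (see \cite{jantzen}).
For any projective functor $\theta$, the bimodule $\theta(A)$ is a summand of $V\otimes A$.
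It is therefore a finitely generated projective right $A$-module, and $\theta=\theta(A)\otimes_A-$ on $A$-modules.

\begin{lemma}\label{coefficient}
Let $\xi$ be dominant, let $\theta$ be an indecomposable projective functor from $\chi_\lambda$ to $\chi_\xi$, and write $\theta^*\Delta(\xi)=P(\nu)$.

(a) For $x\in\Z[W\lambda]$, the coefficient of $e^\xi$ in $\theta x$ is the coefficient of $n(L(\nu))$ in $x$, taken with respect to the numerators of simple modules.

(b) $\theta(A)\neq0$ if and only if $L(\nu)\in\Irr(I)$.
\end{lemma}

\begin{proof}
As $\xi$ is dominant, the coefficient of $e^\xi$ in $n(N)$ is $\dim\Hom(\Delta(\xi),N)$.
So (a) follows by adjunction, and it gives the `if' part of (b).
If $\theta(A)\neq0$ then $\Hom_U(\theta^*U_\xi,A)=\Hom_U(U_\xi,\theta(A))\neq0$.
Hence the bimodule $\theta^*U_\xi/I\theta^*U_\xi$ is non-zero.
By (P1) we have $P(\nu)/IP(\nu)\neq0$, so $I$ kills $L(\nu)$.
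\end{proof}

\begin{corollary}\label{independent}
The lattice $\cK(I)$ is $W$-stable.
The indecomposable projective functors with $\theta(A)\neq0$ induce linearly independent maps $\cK(I)\to\Z[\h^*]$.
\end{corollary}

\begin{proof}
Every $\nu\in W\lambda$ occurs in Lemma~\ref{coefficient}, as we see by taking $\xi\in\nu+\Lambda$ regular.
Hence $\cK(I)$ is the common kernel in $\Z[W\lambda]$ of the $\theta$ with $\theta(A)=0$, and (P3) applies.
Functors with different target central characters are independent of one another.
Those with a given target have distinct weights $\nu$, so the lemma gives the second assertion.
\end{proof}

\begin{definition}\label{matching}
A matching from $I$ to $J$ is an isomorphism of $W$-modules $f:\cK(I)\to\cK(J)$ which sends each $n(L(\nu))$ to some $n(L(\nu'))$ with $\nu'-\nu\in\Lambda$.
It is balanced if $f(x)\equiv x$ for all $x\in\cK(I)$.
\end{definition}

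\begin{lemma}\label{realize}
Every matching $f$ from $I$ to $J$ is induced by an indecomposable projective functor $\theta$, and $\theta(A)$ is an invertible $(A',A)$-bimodule.
\end{lemma}

\begin{proof}
Define $\nu\in\mu+\Lambda$ by $f(n(L(\nu)))=n(L(\mu))$.
The coefficient of $n(L(\nu))$ in $x\in\cK(I)$ is the coefficient of $e^\mu$ in $f(x)$.
This functional is therefore invariant under the stabilizer of $\mu$.
By (\ref{sign}), $\langle\nu,\alpha^\vee\rangle\leq0$ for the simple integral roots orthogonal to $\mu$, and hence for all positive roots orthogonal to $\mu$.
So (P2) provides $\theta$ with $\theta^*\Delta(\mu)=P(\nu)$.
Now $\theta$ and $f$ are $W$-maps $\cK(I)\to\Z[W\mu]$ with the same $e^\mu$-coefficient, by Lemma~\ref{coefficient}.
Thus they coincide, and $\theta$ maps $\Irr(I)$ bijectively to $\Irr(J)$.

Let $M=\theta(A)$.
If $L\in\Irr(I)$ is faithful, the projective module $M$ embeds in $\Hom_\C(L,M\otimes_AL)$.
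Hence $JM=0$.
Let $M'$ be the bimodule obtained in the same way from $f^{-1}$, and put $N=M'\otimes_{A'}M$.
Then $N$ is projective on the right and $N\otimes_AL\cong L$ for all $L\in\Irr(I)$.

Lift a surjection $\Delta(\lambda)\to N\otimes_A L(\lambda)$ to $N\otimes_U\Delta(\lambda)$.
By (P1) the lift comes from an element $z\in N$ which commutes with $A$ and satisfies $z\otimes L(\lambda)\neq0$.
Suppose that $N\neq zA$.
By (P1) and right exactness, $(N/zA)\otimes_AL\neq0$ for some $L\in\Irr(I)$, so $z\otimes L=0$.
As $N$ is projective, this gives $z\in N\Ann L\subset N\Ann L(\lambda)$, a contradiction.
So $a\mapsto za$ maps $A$ onto $N$.
Its kernel kills every $L\in\Irr(I)$, and is zero.
Thus $M'\otimes_{A'}M\cong A$, and $M\otimes_AM'\cong A'$ by symmetry.
\end{proof}

\begin{lemma}\label{ktheory}
Let $\theta_1,\theta_2$ be projective functors such that $\theta_1x\equiv\theta_2x$ for all $x\in\cK(I)$.
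Then $[\theta_1(A)]-[\theta_2(A)]$ is a torsion element of $K_0(A)$.
\end{lemma}

\begin{proof}
Let $W_\lambda$ be the stabilizer of $\lambda$.
By (P2), (P3) and triangularity, $\theta\mapsto n(\theta\Delta(\lambda))$ identifies the complexified Grothendieck group of projective functors starting at $\chi_\lambda$ with $E=\C[\lambda+\Lambda]^{W_\lambda}$.
An element $g\in E$ acts by $e^{w\lambda}\mapsto wg$.
For $L\in\Irr(I)$ of highest weight $\nu-\rho$, write $n(L)=\sum c_we^{w\lambda}$ and define
$$c_L:E\to\C[\nu+\Lambda],\qquad c_L(g)=\sum c_w\,wg.$$
These are maps of finitely generated $\C[\Lambda]^W$-modules.
By Cor.~\ref{independent}, their common kernel $E_0$ is spanned by functors which kill $A$.
Let $\fa$ be the augmentation ideal of $\C[\Lambda]^W$.
As a right module, $V\otimes\theta(A)$ is a sum of $\dim V$ copies of $\theta(A)$.
Hence the map $E\to K_0(A)\otimes\C$, $\theta\mapsto[\theta(A)]$, kills $E_0+\fa E$.

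We must show that $g=\theta_1-\theta_2$ lies in $E_0+\fa E$, and this can be checked after completing at $\fa$.
The completions of $\C[\nu+\Lambda]$ and $E$ are $\C[[\h]]$ and $\C[[\h]]^{W_\lambda}$.
We have $\C[[\h]]=\C[[\h]]^W\otimes{\cal H}$, where ${\cal H}$ is the space of harmonic polynomials.
So $g$ is congruent modulo $\fa\hat E$ to some $g_0\in{\cal H}^{W_\lambda}$.
Each $c_L(g_0)$ is harmonic and $c_L(g_0)\equiv c_L(g)\equiv0$, whence $c_L(g_0)=0$.
By exactness of completion, $g_0\in\hat E_0$.
\end{proof}

\begin{corollary}\label{sufficient}
If there is a balanced matching from $I$ to $J$, then $\Mat_r(A)\cong\Mat_r(A')$ for some $r\geq1$.
\end{corollary}

\begin{proof}
Let $M=\theta(A)$ be as in Lemma~\ref{realize}.
By Lemma~\ref{ktheory} there are $a\geq1$ and $b$ such that $P=M^a$ satisfies $P\oplus A^b\cong A^{a+b}$.
We argue as in \cite{lam}.
We have $P^i\oplus A^b\cong A^{ia+b}$ for all $i$, and $A^b$ is a summand of some $P^j$ since $P$ is a generator.
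If $ia\geq b$ it follows that $P^{i+j}\cong A^{ia}\oplus P^j\cong A^{(i+j)a}$.
Now take endomorphism rings.
\end{proof}

\section{Reduction Modulo $p$}

From now on $A$ and $A'$ are infinite-dimensional, and we assume:
\begin{equation}\label{hyp}
\mbox{if }\g=\so_7\mbox{, then }\GK A\notin\{10,12\}.
\end{equation}

We first recall the results of Brylinski and Kostant \cite{bk}.
Let $S$ be the ring of regular functions on a $G$-equivariant cover of a non-zero nilpotent orbit, and suppose that the centre of $G$ acts trivially on it.
Then $S$ is finite over $\Sym\g$ and has a $G$-stable grading
$$S=\C\oplus S_2\oplus S_3\oplus\cdots,$$
for which $\g\subset S_2$ and the Poisson bracket has degree $-2$.
Every Lie algebra $\fl$ with $\g\subset\fl\subset S_2$ is simple.
If $\fl\neq\g$, then $(\g,\fl)$ is one of
\begin{equation}\label{list}
(G_2,\so_7),\quad(G_2,\so_8),\quad(\so_{2n+1},\so_{2n+2}),\quad(\mathfrak{sp}_{2n},\mathfrak{sl}_{2n}),\quad(F_4,E_6),
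\end{equation}
with $n\geq2$.
(For the other pairs in their table, and in their one case with $S_1\neq0$, the centre acts non-trivially.)

\begin{lemma}\label{shared}
Let $\g\subset\fl\subset S_2$ and let $\g'\subset\fl$ be isomorphic to $\g$.
If $\g=\so_7$, assume that $\dim\Spec S\notin\{10,12\}$.
Then $\g'$ is carried to $\g$ by a product of at most $2\dim\fl$ automorphisms $\exp(\ad x)$, where each $x$ is a root vector of $\g$ or $\g'$.
\end{lemma}

\begin{proof}
We may assume that $\g$ and $\g'$ generate $\fl$.
The products in question then exhaust the adjoint group of $\fl$.
For each pair in (\ref{list}) other than $(\so_7,\so_8)$, the subalgebras of $\fl$ isomorphic to $\g$ form one conjugacy class.
For classical $\fl$ this follows by restricting the natural module, and for $E_6$ see \cite{dynkin}.
In the remaining case, the image of $\Spec S$ in $\so_8^*$ is the closure of a nilpotent orbit of the same dimension.
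It meets $\so_7^\perp$ only at $0$, since $S$ is finite over $\Sym\g$.
But $\so_7^\perp$ contains elements of Jordan type $(3,1^5)$.
So the orbit has type $(2^2,1^4)$ or $(2^4)$, and dimension $10$ or $12$.
\end{proof}

There are finitely many rings $S$, and the assertions about the Lie algebras $\fl$ are first-order.
So all of the above remains true over algebraically closed fields of large characteristic, where the nilpotent orbits have smooth centralizers and the same classification and component groups as over $\C$.

If $R\subset\C$ is a sufficiently large finitely generated subring, the image $A_R$ of $U(\g_R)$ in $A$ is a free $R$-form of $A$.
We write $A_{R'}=A_R\otimes_RR'$ for an $R$-algebra $R'$.

\begin{lemma}\label{prime}
We may choose $R$ so that $A_k$ is prime for every homomorphism from $R$ to an algebraically closed field $k$.
\end{lemma}

\begin{proof}
Let $Ge$ be the dense orbit in the associated variety of $I$.
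By \cite{losev}, $I$ corresponds to an orbit of the component group of $G_e$ on the finite-dimensional simple modules of the finite $W$-algebra.
Let $V$ be one of these modules and let $H\subset G_e$ be its stabilizer.
The multiplicity of $A$ along $Ge$ is $[G_e:H](\dim V)^2$.
Losev and Panin \cite[\S3]{lospan} microlocalize $A$ to an equivariant quantization of the Azumaya algebra ${\cal V}=G\times^H\End V$ on $G/H$.
Taking global sections gives an $\ad\g$-stable algebra filtration on $A$, with $\g$ in degree $2$, such that $\gr A$ is a $\Sym\g$-subalgebra of $\Gamma(G/H,{\cal V})$.
The latter is a finite torsion-free $\C[\overline{Ge}]$-module whose rank is the multiplicity of $A$.
So the filtration is good, and $\gr A$ is an order in the generic fibre of ${\cal V}$.

Thus the centre of $\gr A$ is an affine domain, and $\gr A$ becomes an Azumaya algebra on inverting one regular central element.
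By generic freeness we can enlarge $R$ so that the filtration is defined over $R$, $\gr A_R$ is free, and these properties hold in all geometric fibres.
Then $\gr A_k$ is prime, and so is $A_k$.
\end{proof}

Suppose now that $A$ and $A'$ are Morita equivalent.
Choose $R$ so that Lemma~\ref{prime} holds for both algebras, $\lambda,\mu\in\Lambda\otimes R$, and $A'_R\cong\varepsilon\Mat_d(A_R)\varepsilon$ for a full idempotent $\varepsilon$.
By \cite{cassels}, $R$ embeds in $\Z_p$ for infinitely many primes $p$.
Fix such an embedding with $p$ large.
Let $k=\overline{\mathbb F}_p$, let $\fo$ be its ring of Witt vectors, and let $\K=\fo[1/p]$.

The centre $Z$ of $A_k$ has the Poisson bracket $\{a,b\}=p^{-1}[\tilde a,\tilde b]\bmod p$, where $\tilde a,\tilde b\in A_\fo$ are lifts.
The map $z\mapsto z\varepsilon$ is a Poisson isomorphism onto the centre of $A'_k$.
Sending each element $x$ of a Chevalley basis to $x^p-x^{[p]}$ defines a finite homomorphism $\Sym\g_k\to Z$.
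It respects the brackets up to a sign \cite{kacradul}, which we absorb into the bracket of $Z$.
The group $G_k$ acts on $Z$ through its Frobenius endomorphism, and the homomorphism is equivariant for the action of the target group.

By Lemma~\ref{prime}, $Z$ is a domain.
Since $\lambda\in\Lambda\otimes\Z_p$, the image of $\Spec Z$ in $\g_k^*$ lies in the nilpotent cone \cite{veldkamp}.
So it is the closure of one orbit, of dimension $\GK A$.
The preimage of this orbit in the normalization of $\Spec Z$ is homogeneous and has a complement of codimension at least $2$.
Hence {\it the normalization of $Z$ is one of the rings $S$}, taken over $k$.
The brackets agree because the cover is separable.

It follows that $\n=Z\cap S_{\geq2}$ is the only maximal ideal of $Z$ lying over $0\in\g_k^*$, and the only maximal ideal which is Poisson.
Let $\fl$ be the image of $\n$ in $S_2=S_{\geq2}/S_{\geq3}$.
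It contains $\g_k$, so it is simple.
The kernel of $\n/\n^2\to\fl$ is nilpotent, since $Z\cap S_{\geq j}\subset\n^2$ for large $j$.
Thus $\fl$ is the quotient of the Lie algebra $\n/\n^2$ by its solvable radical, and is a Morita invariant.

\begin{rk}
This construction applies equally to quotients of two different enveloping algebras.
So if $\g,\g'$ are simple, and $U(\g)$, $U(\g')$ have Morita equivalent infinite-dimensional primitive quotients, then $\g\cong\g'$ or the two form a pair in (\ref{list}).
\end{rk}

Let $\m\subset A_\fo$ be the $G$-stable ideal generated by $p$ and the elements $x^p-x^{[p]}$, and put $\hat A=\varprojlim A_\fo/\m^j$.
As $\m$ is generated by a centralizing sequence, it has the Artin--Rees property \cite[\S4.2]{mr}.
So $\hat A$ has no $p$-torsion and $\hat A/p\hat A=A_k\otimes_Z\hat Z$, where $\hat Z$ is the completion at $\n$.
Now $\hat Z$ lies in the domain $\hat S=\prod S_j$, and $A_k$ embeds in a free $Z$-module of finite rank.
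Hence $\hat A/p\hat A$ is an order in a central simple algebra, with centre $\hat Z$.
If $v$ denotes $p$-adic order on $\hat A[1/p]$, then primeness modulo $p$ gives
\begin{equation}\label{valuation}
\min_{x\in\hat A}v(axb)=v(a)+v(b).
\end{equation}
Because $\n$ is intrinsic, the Morita equivalence passes to $\hat A$ and $\hat A'$.
Finally $\hat A=\prod_{\gamma\in Q}\hat A_\gamma$, where $\hat A_\gamma$ is the $\gamma$-eigenspace of $\ad\h$.

\begin{lemma}\label{centroid}
Every bimodule map $c$ from a non-zero ideal $\fa$ of $\hat A[1/p]$ to $\hat A[1/p]$ is a scalar.
In particular the centre of $\hat A$ is $\fo$.
\end{lemma}

\begin{proof}
Let $c\neq0$.
Since $c(a)xb=axc(b)$, formula (\ref{valuation}) shows that $v(c(a))-v(a)$ is constant.
Scale $c$ so that the constant is zero.
Then $c$ reduces to a non-zero bimodule map $\bar c$ on the ideal $(\fa\cap\hat A)/p(\fa\cap\hat A)$ of $\hat A/p\hat A$.
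This ideal contains some $0\neq g\in\hat Z$, and $\bar c$ is multiplication by $f/g$, where $f=\bar c(g)\in\hat Z$.

The operators $\partial=(\ad e_\alpha)^j/j!$ preserve $\fa\cap\hat A$ and commute with $c$.
So $g\,\partial f=f\,\partial g$.
They respect the grading of $\hat S$, so the lowest terms $f_0,g_0$ satisfy the same identities.
Thus $f_0/g_0$ is a $G$-invariant rational function on $\Spec S$, which must be a constant $a$.
If $f-ag$ were non-zero, the same argument would make its lowest term a multiple of $g_0$, which is impossible.
Hence $\bar c=a$.
Subtract a lift of $a$ from $c$ and repeat.
The process converges $p$-adically.
\end{proof}

In other words, the prime ring $\hat A[1/p]$ has extended centroid $\K$.
By Martindale's theorem \cite{martindale}, an identity $\sum a_ixb_i=0$ which holds for all $x$ implies that $\sum a_i\otimes_\K b_i=0$.

\begin{lemma}\label{inner}
Let $e\in\hat A$ be an idempotent, let $B=e\hat Ae$ and let $s\in B$.
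Suppose that $B=\bigoplus_{|j|\leq N}B^j$, where $\ad s$ acts on $B^j$ as the integer $j$.
Then for $t\in\fo^\times$, the automorphism which acts on $B^j$ as $t^j$ is inner.
\end{lemma}

\begin{proof}
By Martindale's theorem, $\prod_j(s\otimes1-1\otimes s-j)=0$ in $\K[s]\otimes\K[s]$.
So $s$ is algebraic, and the roots of its minimal polynomial are simple and differ by integers.
Their mean lies in $\K$, so they all do.
Write $s=c+\sum j\,\varepsilon_j$ with $c\in\K$ and orthogonal idempotents $\varepsilon_j\in B[1/p]$ of sum $1$.
The automorphism is conjugation by $u=\sum t^j\varepsilon_j$.
Since $uBu^{-1}=B$, formula (\ref{valuation}) gives $v(u)+v(u^{-1})=0$.
So $p^{-v(u)}u$ is a unit of $B$.
\end{proof}

\section{Conjugacy of the Two Actions}

The simple $\hat A$-modules $L_1,\dots,L_l$ are restricted $\g_k$-modules, and hence simple $G_k$-modules with restricted highest weights $\omega_1,\dots,\omega_l$.
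Lift the projectors onto their highest weight lines to orthogonal idempotents $e_i\in\hat A_0$, and put $e=\sum e_i$.
Then $B=e\hat Ae$ is the basic algebra of $\hat A$.
Let $\fr$ be its radical, and define $e_i'$, $e'$, $B'$ likewise for $\hat A'$.
The Morita equivalence amounts to an isomorphism $B'\cong B$, which we may take to send $e'_i$ to $e_i$.
We identify the two algebras.

Let $\cA$ be the group of automorphisms of $B$ which fix every $e_i$, and let $\cP$ be its image in the group of outer automorphisms.
Put
$${\bf V}=\prod_{i,j}\GL\big(e_i(\fr/\fr^2)e_j\big).$$
There is a homomorphism $\cA\to{\bf V}$, which maps the inner automorphisms in $\cA$ onto a central torus ${\bf D}$.
The group $\cA$ also acts on the Poisson algebra $\hat Z=Z(B/pB)$, and hence on $\fl$.
We obtain homomorphisms
$$\pi:\cP\to{\bf V}/{\bf D},\qquad\tau:\cP\to\Aut\fl.$$
Let $\cA_1$ be the kernel of $\cA\to{\bf V}\times\Aut\fl$.
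Its image $\cP_1$ is the kernel of $(\pi,\tau)$.

\begin{lemma}\label{sz}
Let $\Gamma$ be a countable locally finite group without elements of order $p$.
Every homomorphism $\Gamma\to\cA/\cA_1$ lifts to $\cA$, and any two lifts are conjugate under $\cA_1$.
The same holds for $\cP$ and $\cP_1$.
\end{lemma}

\begin{proof}
Let $\cA_j$ consist of the elements of $\cA_1$ which are trivial modulo $\fr^{j+1}$, and let $\cP_j$ be its image.
By the Artin--Rees lemma, $\tau$ kills every automorphism which is trivial modulo a high power of $\fr$.
So $\cA=\varprojlim\cA/\cA_j$.
If $\varphi$ is inner modulo every $\fr^j$, then it is inner: apply the Mittag-Leffler condition to the finite length $\fo$-modules $\{u\in B/\fr^j:\varphi(b)u=ub\mbox{ for all }b\}$.
So also $\cP=\varprojlim\cP/\cP_j$.

The map $\varphi\mapsto\varphi-1$ embeds $\cA_j/\cA_{j+1}$ in the space of $B/\fr$-bimodule maps $\fr/\fr^2\to\fr^{j+1}/\fr^{j+2}$.
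Thus each successive quotient $Y$ in either filtration is a $\Z\Gamma$-subquotient of a finite-dimensional $k\Gamma$-module.
By successive approximation it suffices to show that $H^1(\Gamma,Y)=H^2(\Gamma,Y)=0$.
Write $\Gamma$ as an increasing union of finite groups $\Gamma_a$.
These have no higher cohomology in $Y$.
The groups $Y^{\Gamma_a}$ stabilize, because this holds in the ambient module and taking invariants is exact.
The Milnor exact sequence gives the result.
\end{proof}

We regard $T(k)$ as a subgroup of $T(\fo)$ by Teichm\"uller representatives.
Call a homomorphism $T(k)\to\cA$ {\it toral} if it is defined by a decomposition $B=\prod_{\gamma\in Q}B_\gamma$ with the following property: for each $h$ in the coroot lattice, the derivation which acts on $B_\gamma$ as $\gamma(h)$ is inner.
The actions of $T(k)$ coming from $A$ and from $A'$ are toral, and so are their conjugates under $\cA$.

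\begin{lemma}\label{tori}
Let $\rho_1,\rho_2$ be toral.
If the images of $\pi\rho_1$ and $\pi\rho_2$ commute, and $\tau\rho_1=\tau\rho_2$, then $\pi\rho_1=\pi\rho_2$.
\end{lemma}

\begin{proof}
A bimultiplicative map on $T(k)\times T(k)$ is trivial, since $T(k)$ is both divisible and torsion.
So the images of $\rho_1$ and $\rho_2$ commute in ${\bf V}\times\Aut\fl$.
Apply Lemma~\ref{sz} to the group which they generate, and then to each copy of $T(k)$.
After conjugating $\rho_1$ and $\rho_2$ by elements of $\cA_1$, we may assume that they commute in $\cA$.

Consider the action $\delta=\rho_1\rho_2^{-1}$, which is trivial on $\fl$.
A basis of $\g_k\subset\fl$ lifts to $\delta$-invariant elements $x_1,\dots,x_d\in\hat Z$.
Their lowest terms in $\hat S$ generate an ideal of finite codimension in $S$.
Hence $\hat S$, $\hat Z$ and $B/pB$ are finite modules over $k[[x_1,\dots,x_d]]$.
It follows that $\delta$ has only finitely many weights on $B/pB$, and therefore on $B$.
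Along any cocharacter of $T$, these weights are the eigenvalues of a difference of two inner derivations.
By Lemma~\ref{inner}, $\delta$ acts by inner automorphisms.
\end{proof}

The action of $G(\fo)$ on $\hat A$ fixes the isomorphism class of each $L_i$, so it gives a homomorphism $\psi:G(\fo)\to\cP$.
The composite $(\pi,\tau)\psi$ factors through a morphism of algebraic groups defined on $G_k$.
Indeed, $\pi\psi$ is read off from the rational action of $G_k$ on the first two radical layers of $\hat A$.
A root element $x_\alpha(t)$ acts on $\fl$ as $\exp(t^p\ad\iota(e_\alpha))$, where $\iota:\g_k\to\fl$ is the inclusion.
Define $\psi'$ and $\iota'$ in the same way from $A'$.

Let $\Gamma\subset G(\fo)$ be generated by $T(k)$ and the standard lifts of the simple reflections to $G(\Z)$.
Then $\Gamma/T(k)=W$, so $\Gamma$ satisfies the hypothesis of Lemma~\ref{sz}.

\begin{lemma}\label{conjugate}
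After replacing $I$ by its image under a diagram automorphism, the restrictions of $\psi$ and $\psi'$ to $\Gamma$ are conjugate in $\cP$.
\end{lemma}

\begin{proof}
By (\ref{hyp}) and Lemma~\ref{shared}, we can conjugate $\psi'$ so that $\iota$ and $\iota'$ have the same image.
They then differ by an automorphism of $\g_k$.
We remove its inner part by conjugating by an element of $\psi(G(\fo))$, and its outer part by twisting $I$.
Now $\iota=\iota'$, so $\tau\psi=\tau\psi'$.

Let $H\subset({\bf V}/{\bf D})\times\Aut\fl$ be generated by the two images of $G(k)$.
It is a connected perfect algebraic group, so $\bar H=H/R_u(H)$ is semisimple.
Every element of $H$ lifts to $\cA$.
Let $N$ be the kernel of $H\to\Aut\fl$.
We claim that $N^\circ$ is unipotent.

If not, its image $\bar N^\circ$ is a non-empty product of simple factors of $\bar H$.
One of the two copies of $G$, and hence its torus $T$, then projects non-trivially to the adjoint group of $\bar N^\circ$.
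Let $\rho_1$ be the toral action of this $T$, and choose a maximal torus of $H$ containing its image.
Some $x\in N^\circ$, representing an element of the Weyl group of $\bar N^\circ$, normalizes the maximal torus without centralizing the image of $T$.
Lift $x$ to $\cA$ and put $\rho_2=x\rho_1x^{-1}$.
This pair contradicts Lemma~\ref{tori}, which proves the claim.

So $N$ has finite central image in $\bar H$.
The two maps $G(k)\to\bar H$ agree modulo this image, and as $G(k)$ is perfect they are equal.
Consider the two maps $\Gamma\to H$.
The group $H(k)$ is locally finite.
By the Schur--Zassenhaus theorem, for each finite subgroup of $\Gamma$ the closed set of elements of $R_u(H)$ conjugating one restriction to the other is non-empty.
These sets form a filtered family, so they have a common point.
Conjugating by a lift of this point, we arrange that $\psi$ and $\psi'$ agree on $\Gamma$ modulo $\cP_1$.
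Lemma~\ref{sz} completes the proof.
\end{proof}

Alter the identification $B'\cong B$ so that $\psi=\psi'$ on $\Gamma$, and let
$$\cM=\hat A'e'\otimes_Be\hat A$$
be the resulting invertible $(\hat A',\hat A)$-bimodule.
Then for each $g\in\Gamma$ there is a bijection $\varphi_g$ of $\cM$ such that $\varphi_g(a'ma)=g(a')\varphi_g(m)g(a)$.
By Lemma~\ref{centroid} it is unique up to a factor in $\fo^\times$.
None of our alterations has changed the dimensions of corresponding simple modules.

\begin{lemma}\label{grading}
We have $\cM=\prod_{\gamma\in\Lambda}\cM_\gamma$, where $\cM_\gamma$ consists of the $m$ such that $hm-mh=\gamma(h)m$ for all $h\in\h_\fo$.
The induced grading of $\cM\otimes_{\hat A}L_i$ has a $W$-invariant character $\kappa_i\in\Z[\Lambda]$.
\end{lemma}

\begin{proof}
The pairs $(t,\varphi_t)$ with $t\in T(k)$ form a central extension of $T(k)$ by $\fo^\times$.
It is abelian, by the first remark in the proof of Lemma~\ref{tori}.
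It splits, because $k^\times$ is divisible and $1+p\fo$ is a $\Z_p$-module.
So $T(k)$ acts on $\cM$, and acts diagonally on each $\cM/\cM\m^j$.
The bimodule $\cM$ has endomorphism ring $\fo$, so it is indecomposable, and the characters which occur lie in one coset of $Q$.
After twisting the splitting, we obtain a grading of $\cM$ by $Q$.

The operator which acts in degree $\gamma$ as $m\mapsto hm-mh-\gamma(h)m$ is a bimodule endomorphism, hence a scalar $c(h)$.
So $\cM$ is the product of the eigenspaces $\cM_\gamma$ with $\gamma\in c+Q$.
If $g\in\Gamma$ lifts $w\in W$, then $\varphi_g(\cM_\gamma)=\cM_{w\gamma}$.
Hence $\gamma-s_\alpha\gamma\in Q$ for each simple root $\alpha$ and each $\gamma$ which occurs, that is, $\gamma\in\Lambda$.
The maps $\varphi_g\otimes g$ show that $\kappa_i$ is $W$-invariant.
\end{proof}

\section{The Isomorphism Problem}

We now apply $\cM$ to highest weight modules.
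Put $\Lambda_p=\Lambda\otimes\Z_p$.
Let $\cC$ be the class of $p$-torsion-free $\hat A$-modules $N$ whose $\h$-eigenspaces $N_\eta$ have finite rank, and vanish outside a finite union of sets $\nu-Q_+$ with $\nu\in\Lambda_p$.
Define $\cC'$ likewise for $\hat A'$.

If $N\in\cC$, then $\bigoplus N_\eta[1/p]$ is an $A_\K$-module.
It has a central character, so it is of finite length and lies in category ${\cal O}$.
The modules $L(\nu)$ with $\nu\in W\lambda$ are defined over the fraction field of $R$, so their characters and annihilators correspond over $\K$ and over $\C$.
Thus $N$ has a numerator $n(N)\in\cK(I)$, which is a non-negative combination of the basis elements.

\begin{lemma}\label{lattice}
For each $L\in\Irr(I)$ there is a module $N\in\cC$ with $n(N)=n(L)$.
\end{lemma}

\begin{proof}
Let $L_\fo\subset L_\K$ be generated over $A_\fo$ by a highest weight vector.
Its weight spaces are free of finite rank.
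Let $X=\bigcap_j\m^j(L_\fo/p^aL_\fo)$.
By the Artin--Rees property, $\m X=X$.
On $X/pX$ the elements $h^p-h$ act as zero, and the central elements $e_\alpha^p$ with $\alpha>0$ act nilpotently.
If $X\neq0$, it therefore has a non-zero graded quotient $X'$ with $X'=\sum_{\alpha>0}e_{-\alpha}^pX'$.
This is impossible at a maximal weight of $X'$.
So $X=0$ for all $a$, and the $\m$-adic topology induces the $p$-adic topology on each weight space of $L_\fo$.
The $\m$-adic completion $N$ of $L_\fo$ is thus the product of these weight spaces.
\end{proof}

\begin{lemma}\label{necessary}
The functor $F=\cM\otimes_{\hat A}-$ induces a matching from $I$ to $J$.
If $F$ preserves the dimensions of simple modules, the matching is balanced.
\end{lemma}

\begin{proof}
Let $v_i\in L_i$ be a highest weight vector.
Choose homogeneous elements $m_{ij}\in\cM e_i$, of degrees $\gamma_{ij}$, such that the $m_{ij}\otimes v_i$ form a basis of $\cM\otimes L_i$.
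Since $\cM$ is projective, these elements give an isomorphism of right modules $\bigoplus_{i,j}e_i\hat A\to\cM$.
For $N\in\cC$ we obtain $FN=\bigoplus m_{ij}\otimes e_iN$, and $h$ acts on the summand indexed by $(i,j)$ as $h+\gamma_{ij}(h)$.
So $FN\in\cC'$.
Put $y_i=e^{-\omega_i}\ch(e_iN)$.
The above decomposition, and the same one for the bimodule $\hat A$, give
\begin{equation}\label{twochars}
\ch FN=\sum_i\kappa_i\,y_i,\qquad\ch N=\sum_i(\ch L_i)\,y_i.
\end{equation}
The element $(h-\omega_i(h))e_i$ lies in the radical of the local ring $e_i\hat Ae_i$.
Hence all weights of $e_iN$ are congruent to $\omega_i$ modulo $p$, and $y_i$ is supported on $p\Lambda_p$.

Let $\omega$ run over the restricted weights, and let $\ell_\omega$ be the character of the simple $G_k$-module of highest weight $\omega$.
The $\omega$ represent the cosets of $p\Lambda_p$ in $\Lambda_p$.
By considering a maximal term, we see that the $\ell_\omega$ are linearly independent over the series which are supported on $p\Lambda_p$ and in finitely many sets $\nu-Q_+$.
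Let $D^{(p)}$ be obtained from $D$ by $e^\nu\mapsto e^{p\nu}$, so that $\St=D^{(p)}/D$ is the Steinberg character.
For $\nu\in\Lambda$, the product $\St\cdot e^\nu$ is the character of a baby Verma module for $G_1T$.
It is therefore a finite combination of the $\ell_\omega$ with coefficients in $\Z[p\Lambda]$ \cite[II.9]{rags}.
Hence there are unique additive maps $q_\omega:\Z[\Lambda_p]\to\Z[p\Lambda_p]$ such that
$$\St\cdot x=\sum_\omega\ell_\omega\,q_\omega(x).$$
By uniqueness they commute with $W$.

Multiply (\ref{twochars}) by $D^{(p)}$.
The second equation gives $D^{(p)}y_i=q_{\omega_i}(n(N))$, and so
\begin{equation}\label{formula}
\St\cdot n(FN)=\sum_i\kappa_i\,q_{\omega_i}(n(N)),\qquad
\St\cdot n(N)=\sum_i(\ch L_i)\,q_{\omega_i}(n(N)).
\end{equation}
Thus $n(N)\mapsto n(FN)$ is well defined, and by Lemma~\ref{lattice} it extends to an additive map $f:\cK(I)\to\cK(J)$.
This map commutes with $W$ by Lemma~\ref{grading}, and it preserves the classes of weights modulo $\Lambda$.
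The inverse bimodule gives the inverse map.
Both $f$ and $f^{-1}$ have non-negative integer matrices in the bases of simple modules, so these are permutation matrices.
Hence $f$ is a matching.

If $F$ preserves dimensions, each $\kappa_i-\ch L_i$ expands as a $W$-invariant power series without constant term.
The series $\St$ is a unit.
Subtracting the equations (\ref{formula}) gives $f(x)\equiv x$ over $\K$.
The two sides have coefficients in the fraction field of $R$, so the congruence holds over $\C$.
\end{proof}

We can now state the main results.

\begin{theorem}\label{morita}
Let $\g$ be a complex simple Lie algebra and let $I,J$ be primitive ideals of infinite codimension in $U$.
If $\g=\so_7$, assume that $\GK U/I\notin\{10,12\}$.
The following are equivalent.

(a) $U/I$ and $U/J$ are Morita equivalent.

(b) There is a matching from $\sigma(I)$ to $J$ for some diagram automorphism $\sigma$.

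(c) For some diagram automorphism $\sigma$, an indecomposable projective functor restricts to an equivalence from $U/\sigma(I)$-modules to $U/J$-modules.
\end{theorem}

\begin{proof}
Lemmas~\ref{conjugate} and \ref{necessary} show that (a) implies (b).
Lemma~\ref{realize} shows that (b) implies (c), which implies (a).
\end{proof}

In particular, the associated variety of $I$, and its infinitesimal character modulo $\Lambda$, are Morita invariants of $U/I$ up to automorphisms of the root system.

\begin{theorem}\label{stable}
Under the same hypotheses, $\Mat_r(U/I)\cong\Mat_r(U/J)$ for some $r\geq1$ if and only if there is a balanced matching from $\sigma(I)$ to $J$ for some diagram automorphism $\sigma$.
\end{theorem}

\begin{proof}
An isomorphism of the matrix rings is defined over a suitable ring $R$.
The resulting equivalence between $\hat A$ and $\hat A'$ preserves the dimensions of simple modules, and hence so does $F$.
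Now apply Lemma~\ref{necessary}.
The converse is Cor.~\ref{sufficient}.
\end{proof}

We keep these hypotheses in the following two corollaries.

\begin{corollary}\label{regular}
Suppose that $I$ or $J$ has regular central character.
Then $U/I$ and $U/J$ are Morita equivalent if and only if both central characters are regular and $J$ is obtained from some $\sigma(I)$ by translation between dominant regular weights.
Every matching between such ideals is induced by a translation functor.
\end{corollary}

\begin{proof}
Sufficiency is the translation principle.
For the converse we may assume by symmetry that $\mu$ is regular.
Take a matching, and let $\nu$ and $\theta$ be as in the proof of Lemma~\ref{realize}.
By (\ref{sign}), $n(L(\mu))$ is anti-invariant under the integral Weyl group, and so $n(L(\nu))$ is too.
Hence $\nu$ is dominant and regular.
Thus $\theta^*\Delta(\mu)=\Delta(\nu)$, and $\theta$ is the translation functor from $\nu$ to $\mu$.
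\end{proof}

\begin{corollary}\label{flags}
Let $I$ be the annihilator of a module $M$ induced from a one-dimensional module of a proper standard parabolic subalgebra $\fp$.
Suppose that $M$ has highest weight $\lambda-\rho$, with $\lambda$ dominant and regular.
Then $U/I\cong U/J$ if and only if $J=\sigma(I)$ for a diagram automorphism $\sigma$.
\end{corollary}

\begin{proof}
Suppose that the quotients are isomorphic.
After twisting $I$, there is a balanced matching $f$ from $I$ to $J$.
By Cor.~\ref{regular} it has the form $e^{w\lambda}\mapsto e^{w\mu}$, where $\mu\in\lambda+\Lambda$ is dominant and regular.
Apply it to $n(M)$.
If $W_\fp$ is the Weyl group of the Levi factor, we find that
$$\sum_{w\in W_\fp}\det(w)e^{w\mu}\equiv\sum_{w\in W_\fp}\det(w)e^{w\lambda}.$$
A congruence between $W_\fp$-anti-invariant series survives division by the Weyl denominator of the Levi factor, as one sees by antisymmetrizing the coefficients of the $W$-invariants.
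We obtain a congruence between two irreducible characters of the Levi factor, the second of degree one.
The constant terms show that the first has degree one, and the linear terms then give $\mu=\lambda$.
So $\Irr(I)=\Irr(J)$ and $I=J$.
\end{proof}

\section{Isomorphisms in type $C$}

Let $\g=\mathfrak{sp}_{2m}$ with $m\geq3$, so that $\Lambda=\Z^m$.
Let $\Sigma$ be the set of weights $\lambda=(\lambda_1,\dots,\lambda_m)$ with all $\lambda_i\in\frac12+\Z$ and $\lambda_1>\dots>\lambda_m>0$.
For $\lambda\in\Sigma$, let $J_\lambda=\Ann L(\lambda)$ be the maximal ideal with central character $\chi_\lambda$.
If $\lambda^0=(m-\frac12,\dots,\frac32,\frac12)$, then $L(\lambda^0)$ is the even oscillator module, and $A^0=U/J_{\lambda^0}$ is the even part of the $m$th Weyl algebra.
Put
$$a(\lambda)=\prod_{i<j}(\lambda_i^2-\lambda_j^2),\qquad b(\lambda)=\prod_i\lambda_i.$$

Each $\lambda\in\Sigma$ is regular, with integral root system of type $D_m$.
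The dominant weights in $W\lambda$ are $\lambda^+=\lambda$ and $\lambda^-=(\lambda_1,\dots,\lambda_{m-1},-\lambda_m)$.
At a regular central character, $\Ann L(\nu)$ is maximal exactly when $\nu$ is dominant \cite{jantzen}.
So $\Irr(J_\lambda)=\{L(\lambda^+),L(\lambda^-)\}$.
The numerators are the alternating sums over the Weyl group of $D_m$:
$$2n(L(\lambda^\pm))=\det(e^{\lambda_ix_j}+e^{-\lambda_ix_j})\pm\det(e^{\lambda_ix_j}-e^{-\lambda_ix_j}).$$
The two determinants are $W$-invariant multiples of $a(x)$ and $a(x)b(x)$ respectively.
Their lowest terms give
\begin{equation}\label{expansion}
n(L(\lambda^\pm))\equiv c\,a(\lambda)\,a(x)\pm c'\,a(\lambda)b(\lambda)\,a(x)b(x),
\end{equation}
where $c,c'$ are non-zero constants.
The polynomial $a(x)b(x)$ is a non-zero multiple of the product of the positive roots.
So $a(x)$ and $a(x)b(x)$ are non-zero in the coinvariant algebra, and they have different degrees.

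\begin{theorem}\label{typeC}
Let $\lambda,\mu\in\Sigma$.
The simple algebras $U/J_\lambda$ and $U/J_\mu$ are isomorphic if and only if $a(\lambda)=a(\mu)$ and $b(\lambda)=b(\mu)$.
\end{theorem}

\begin{proof}
Necessity follows from Thm.~\ref{stable} and (\ref{expansion}), since $b$ is positive on $\Sigma$.

For the converse, $L(\lambda^{0\pm})\mapsto L(\lambda^\pm)$ defines a matching.
By Lemma~\ref{realize}, $U/J_\lambda\cong\End_{A^0}(P_\lambda)$, where $P_\lambda$ is the image of $A^0$ under the corresponding projective functor.
Suppose that $\lambda\neq\mu$ have the same values of $a$ and $b$.
By (\ref{expansion}) and Lemma~\ref{ktheory}, the class $[P_\lambda]-[P_\mu]$ is torsion.
But $A^0$ is Morita equivalent to the skew group ring of $\Z/2\Z$ over the Weyl algebra, so $K_0(A^0)\cong\Z^2$ by Quillen's theorem \cite[\S12.6]{mr}.
Hence $P_\lambda$ and $P_\mu$ are stably isomorphic.

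The ring $A^0$ is a simple noetherian domain of Krull dimension $m$.
By Stafford's cancellation theorem (\cite{stafford}, \cite[\S11.7]{mr}), stably isomorphic finitely generated projective $A^0$-modules of rank at least $m+2$ are isomorphic.
The rank of $P_\lambda$ is the Goldie rank of $U/J_\lambda$.
By Joseph's theorem \cite{joseph}, this is proportional to the lowest term of $n(L(\lambda))$ as a function of $\lambda$, so it equals $a(\lambda)/a(\lambda^0)$.

We may assume that $\lambda\neq\lambda^0$.
Then $\lambda-\lambda^0$ is a partition with $j\geq1$ non-zero parts.
Adding a partition to an element of $\Sigma$ does not decrease any factor of $a$.
So the rank is at least its value at $\lambda^0+(1^j,0^{m-j})$, which is
$$\binom{2m}{j}-\binom{2m}{j-1}\geq2m-1\geq m+2.$$
Hence $P_\lambda\cong P_\mu$, and their endomorphism rings are isomorphic.
\end{proof}

\begin{corollary}\label{exotic}
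For every $m\geq3$ there are infinitely many pairs of maximal ideals of $U(\mathfrak{sp}_{2m})$ which have distinct central characters and isomorphic infinite-dimensional quotients.
No automorphism of $\mathfrak{sp}_{2m}$ carries one member of a pair to the other.
\end{corollary}

\begin{proof}
If $t^m=b(\lambda)^2$, then replacing each $\lambda_i$ by $t/\lambda_i$ and reversing the order preserves both $a$ and $b$.
Choose distinct integers $k_1,\dots,k_m$ with sum zero, forming a set which is not stable under negation, and let $N\geq\max|k_i|$.
The weights with coordinates $\frac12 3^{N+k_i}$ and $\frac12 3^{N-k_i}$, in decreasing order, are distinct elements of $\Sigma$ related in this way.
Every automorphism of $\mathfrak{sp}_{2m}$ is inner, so it fixes all ideals of $U$.
\end{proof}

The example in the introduction is the case $\lambda=\frac12(75,9,5)$, $t=225/4$, $\mu=\frac12(45,25,3)$ of the same substitution.
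The common Goldie rank of the two quotients is $565950$.

\begin{thebibliography}{99}

\bibitem{bavjord} V.~V.~Bavula and D.~A.~Jordan, Isomorphism problems and groups of automorphisms for generalized Weyl algebras, {\it Trans. Amer. Math. Soc.} 353 (2001).

\bibitem{bkk} A.~Belov-Kanel and M.~Kontsevich, Automorphisms of the Weyl algebra, {\it Lett. Math. Phys.} 74 (2005).

\bibitem{bg} J.~N.~Bernstein and S.~I.~Gelfand, Tensor products of finite and infinite dimensional representations of semisimple Lie algebras, {\it Compositio Math.} 41 (1980).

\bibitem{borhojantzen} W.~Borho and J.~C.~Jantzen, \"Uber primitive Ideale in der Einh\"ullenden einer halbeinfachen Lie-Algebra, {\it Invent. Math.} 39 (1977).

\bibitem{bk} R.~Brylinski and B.~Kostant, Nilpotent orbits, normality, and Hamiltonian group actions, {\it J. Amer. Math. Soc.} 7 (1994). The results used here are summarized in Theorems 1--4 and \S2 of the announcement, {\it Bull. Amer. Math. Soc.} 26 (1992).

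\bibitem{cassels} J.~W.~S.~Cassels, An embedding theorem for fields, {\it Bull. Austral. Math. Soc.} 14 (1976).

\bibitem{castellan} S.~Castellan, Automorphism groups of deformations and quantizations of Kleinian singularities, arXiv:2309.17350.

\bibitem{dixmier} J.~Dixmier, Quotients simples de l'alg\`ebre enveloppante de $\mathfrak{sl}_2$, {\it J. Algebra} 24 (1973).

\bibitem{dynkin} E.~B.~Dynkin, Semisimple subalgebras of semisimple Lie algebras, {\it Mat. Sbornik} 30 (1952).

\bibitem{hodges} T.~J.~Hodges, Morita equivalence of primitive factors of $U(\mathfrak{sl}(2))$, {\it Contemp. Math.} 139 (1992).

\bibitem{jantzen} J.~C.~Jantzen, {\it Einh\"ullende Algebren halbeinfacher Lie-Algebren}, Springer, 1983.

\bibitem{rags} J.~C.~Jantzen, {\it Representations of Algebraic Groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem{joseph} A.~Joseph, Goldie rank in the enveloping algebra of a semisimple Lie algebra I, II, {\it J. Algebra} 65 (1980).

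\bibitem{kacradul} V.~Kac and A.~Radul, Poisson structure for restricted Lie algebras, in {\it The Gelfand Mathematical Seminars 1996--1999}, Birkh\"auser, 2000.

\bibitem{levy} P.~Levy, Isomorphism problems of noncommutative deformations of type $D$ Kleinian singularities, {\it Trans. Amer. Math. Soc.} 361 (2009).

\bibitem{losev} I.~Losev, Finite-dimensional representations of $W$-algebras, {\it Duke Math. J.} 159 (2011).

\bibitem{lospan} I.~Losev and I.~Panin, Goldie ranks of primitive ideals and indexes of equivariant Azumaya algebras, {\it Mosc. Math. J.} 21 (2021), arXiv:1802.05651.

\bibitem{martindale} W.~S.~Martindale, Prime rings satisfying a generalized polynomial identity, {\it J. Algebra} 12 (1969).

\bibitem{mr} J.~C.~McConnell and J.~C.~Robson, {\it Noncommutative Noetherian Rings}, revised ed., Amer. Math. Soc., 2001.

\bibitem{rouquier} R.~Rouquier, Automorphismes, graduations et cat\'egories triangul\'ees, {\it J. Inst. Math. Jussieu} 10 (2011).

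\bibitem{soergel} W.~Soergel, Kategorie ${\cal O}$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe, {\it J. Amer. Math. Soc.} 3 (1990).

\bibitem{stafford} J.~T.~Stafford, Generating modules efficiently: algebraic $K$-theory for noncommutative Noetherian rings, {\it J. Algebra} 69 (1981).

\bibitem{tik1} A.~Tikaradze, On automorphisms of enveloping algebras, arXiv:1705.08035.

\bibitem{tik2} A.~Tikaradze, Derived invariants of the fixed ring of enveloping algebras of semisimple Lie algebras, arXiv:1908.06551.

\bibitem{veldkamp} F.~D.~Veldkamp, The center of the universal enveloping algebra of a Lie algebra in characteristic $p$, {\it Ann. Sci. \'Ecole Norm. Sup.} 5 (1972).

\end{thebibliography}

\end{document}
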